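\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

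\title[Real rank and K\"ahler actions]
{Real rank and K\"ahler actions of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $g\geq 12$, a noncompact simple Lie group containing a Zariski
dense quotient of the mapping class group of a closed surface of genus $g$ has real
rank at least $g$. As an application, we determine the critical dimensions in the
K\"ahler version of Zimmer's problem for this group. A holomorphic action on a compact
K\"ahler manifold of dimension less than $2g$ has zero entropy, and its image is
virtually solvable unless it is the symplectic action on $\PP^{2g-1}$. All these
bounds are attained.
\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}

\section{Introduction}

Let $S$ be a closed connected oriented surface of genus $g\geq 3$, and let $\Mod(S)$
be its mapping class group. The action on $H_1(S;\Z)$ maps $\Mod(S)$ onto a lattice in
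$\Sp(2g,\R)$, a group of real rank $g$. It also makes $\Mod(S)$ act holomorphically on
$\PP^{2g-1}$ and, with positive entropy, on the $2g$-th power of an elliptic curve.

A lattice in a simple Lie group of real rank $r\geq 2$ obeys two restrictions. By
Margulis superrigidity, it has no Zariski dense image in a noncompact simple group of
smaller rank. By Cantat's solution~\cite{ca} of the K\"ahler case of Zimmer's
conjecture, its holomorphic actions on compact K\"ahler manifolds of dimension less
than $r$ have finite image; see also~\cite{cz}. We consider the corresponding problem
for $\Mod(S)$.

\begin{question}
What is the least real rank of a noncompact simple Lie group in which $\Mod(S)$ has a
Zariski dense image? What is the least dimension of a compact K\"ahler manifold on which
$\Mod(S)$ acts with positive entropy, or with an image that is not virtually solvable?
\end{question}

The known lower bounds concern dimension rather than rank. Franks and
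Handel~\cite{fh} and Korkmaz~\cite{ko} showed that complex representations of
dimension less than $2g$ are trivial. Kim and Wan~\cite{kw} recently showed that, for
large $g$, irreducible representations of polynomially bounded dimension factor
through $\Sp(2g,\Z)$. Bridson~\cite{b2} found fixed points in complete CAT$(0)$ spaces
of dimension less than $g$. These results say nothing about ${\rm SU}(2,q)$ when $q$
is large, or about the cohomology of a manifold with large Betti numbers. Cantat and
Xie~\cite{cx} proved that a \emph{faithful} algebraic action requires dimension at
least $2g-1$, but $\Mod(S)$ has many infinite proper quotients.

We answer the question for $g\geq 12$. The real rank of a real linear algebraic group
is the dimension of a maximal split torus.

\begin{Theorem}\label{thm:rank}
Let $H$ be a real linear algebraic group of real rank $r$. Suppose that $g\geq 12$ and
$r\leq g-1$, or that $g\geq 3$ and $r\leq g-2$. Then, for every homomorphism
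$\Mod(S)\to H$, the Zariski closure of the image is compact modulo its unipotent
radical.
\end{Theorem}

A compact group of isometries of a symmetric space of noncompact type fixes a point,
and an algebraic group with nontrivial unipotent radical fixes a point at infinity.
This gives the following corollary.

\begin{Corollary}
Let $g\geq 12$. Every isometric action of $\Mod(S)$ on a symmetric space of noncompact
type and of rank less than $g$ fixes a point of the space or of its visual boundary.
\end{Corollary}

The bound is a property of the whole group: the Prym representations~\cite{lo2} map
finite index subgroups onto lattices in $\Sp(2g-2,\R)$.

Our second result concerns the group $\Aut(X)$ of holomorphic automorphisms of a
complex manifold $X$.

\begin{Theorem}\label{thm:kahler}
Let $g\geq 12$, let $X$ be a compact connected K\"ahler manifold of complex dimension
at most $2g-1$, and let $\phi:\Mod(S)\to\Aut(X)$ be a homomorphism. Then
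\begin{enumerate}
\item every element of the image of $\phi$ has zero topological entropy, and
\item either the image of $\phi$ is virtually solvable, or $X\cong\PP^{2g-1}$ and
$\phi$ is conjugate to the action on $\PP(H_1(S;\C))$.
\end{enumerate}
\end{Theorem}

We do not prove that the virtually solvable images are finite. That statement turns
out to be equivalent to Ivanov's conjecture, for which see~\cite{ho}.

\begin{Corollary}\label{cor:ivanov}
Let $g\geq 12$. All holomorphic actions of $\Mod(S)$ on compact connected K\"ahler
manifolds of dimension at most $2g-2$ have finite image if and only if all finite
index subgroups of $\Mod(S)$ have finite abelianization.
\end{Corollary}

The proofs begin by showing that an eigenvalue of modulus different from one must
already appear on a one-holed torus or on a four-holed sphere. For this we evaluate
the energy of a harmonic metric on boundary curves of moduli space. Toledo classes of
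quantum representations were studied on the same compactification by Deroin and
March\'e~\cite{dm}. This step produces $g-1$ commuting unbounded subgroups, which is
one too few. In the borderline case, the theorem of~\cite{fh,ko} forces boundary twists
to act trivially, and this contradicts an inequality of Milnor--Wood type on a
five-holed sphere. For Theorem~\ref{thm:kahler} we add the sequences of nef
eigenclasses introduced by Dinh and Sibony~\cite{ds} and Zhang~\cite{zh}.

\section{Algebraic preliminaries}

Let $K$ be the real numbers, the complex numbers or the quaternions. Modules are finite
dimensional $K$-vector spaces with a linear group action, and eigenvalues are those of
the underlying real linear maps. A group is \emph{distal} on a module if all its
eigenvalues have modulus one. By Burnside's theorem, this means that it is bounded on
each composition factor. Otherwise we call the group \emph{active} on the module.

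\begin{lemma}\label{lem:commute}
Let $\Gamma_1,\dots,\Gamma_m$ be pairwise commuting active subgroups of $\GL(V)$, each
generated by elements whose eigenvalues have modulus one.
\begin{enumerate}
\item A real algebraic subgroup containing them has real rank at least $m$.
\item If their product is irreducible, then the $\Gamma_1$-module $V$ is a sum of at
least $2^{m-1}$ copies of an irreducible module of dimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose an element of $\Gamma_i$ with hyperbolic part $\exp h_i\neq 1$. For $j\neq
i$, the group $\Gamma_j$ preserves each eigenspace of $h_i$ and has real determinant
$\pm1$ on it. Hence $\tr(h_ih_j)=0$. Since $\tr(h_i^2)>0$, the commuting elements $h_i$
are linearly independent.

(2) The $\Gamma_1$-module $V$ is isotypic, say $V=M^\mu$. If $\dim M=1$, then the
absolute value is a homomorphism on $\Gamma_1$ which is trivial on generators, so
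$\Gamma_1$ is distal. Thus $\dim M\geq 2$. The other groups act irreducibly, and with
the same eigenvalues as on $V$, on $\Hom_{\Gamma_1}(M,V)$. This space has dimension
$\mu$ over the division algebra $\End_{\Gamma_1}(M)$, so $\mu\geq 2^{m-1}$ by
induction.
\end{proof}

For a module $V$, let $w(V)$ be the minimum of $\frac12\dim_KV$ and of the Witt
indices of the invariant nondegenerate Hermitian forms on $V$. When $K=\R$, Hermitian
means symmetric. If the group is active and $\dim V\geq 2$, then $w(V)\geq 1$.

\begin{lemma}\label{lem:w}
If $U_1,\dots,U_n$ are the composition factors of $V$ under a subgroup, then
$\sum w(U_i)\leq w(V)$.
\end{lemma}

\begin{proof}
The sum is at most $\frac12\dim V$. Suppose that $V$ has an invariant nondegenerate
Hermitian form, and let $U$ be an irreducible submodule for the subgroup. If $U$ is
nondegenerate, the indices of $U$ and $U^\perp$ add up to at most that of $V$.
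Otherwise $U$ is isotropic, $\dim V/U^\perp=\dim U$, and the index of $U^\perp/U$ is
that of $V$ minus $\dim U$. In both cases we conclude by induction.
\end{proof}

\begin{lemma}\label{lem:unip}
If $x$, $y$ and $xy$ are unipotent in $\GL(2,K)$, then $x$ and $y$ fix a common nonzero
vector.
\end{lemma}

\begin{proof}
Otherwise the images of $x^{-1}-1$ and $y-1$ are distinct lines. A nonzero vector $v$
fixed by $xy$ satisfies $(y-1)v=(x^{-1}-1)v$, so both sides vanish, a contradiction.
\end{proof}

\section{Mapping class groups and subsurfaces}

From now on $G=\Mod(S)$ and $k=g-1$. The Dehn twist about a curve $a$ is written $t_a$.
For a compact connected subsurface $Y$, let $Y^c$ be the closure of its complement, and
let $G_Y$ be the image in $G$ of the group $\Mod(Y)$ of mapping classes fixing
$\partial Y$ pointwise. The group $G_Y$ is generated by Dehn twists, and it is perfect
if $Y$ has genus at least three. We refer to~\cite{fm} for such standard facts.

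\begin{theorem}[\cite{fh,ko}]\label{thm:small}
If $Y$ has genus $h\geq 3$, then $\Mod(Y)$ has no nontrivial complex representation of
dimension less than $2h$.
\end{theorem}

In particular, \emph{$G$ acts trivially on every set with at most $2g-1$ elements}.

\begin{theorem}[\cite{b1,as}]\label{thm:qu}
In every finite dimensional complex representation of $G$, the eigenvalues of every
Dehn twist are roots of unity.
\end{theorem}

The next result is needed only for part (2) of Theorem~\ref{thm:kahler}.

\begin{theorem}[\cite{ko}; \cite{kw}, Theorem 1.1]\label{thm:kw}
Let $g\geq 4$. An irreducible complex representation of $G$ of dimension less than
$2g^2-g-1$ is trivial or isomorphic to $H_1(S;\C)$.
\end{theorem}

Let $\tG$ be the universal central extension of $G$, with kernel $Z=H_2(G;\Z)$, and let
$\tG_Y$ be the preimage of $G_Y$. If $Y$ and $Y'$ have disjoint interiors and $G_Y$ is
perfect, then $\tG_Y$ and $\tG_{Y'}$ commute. Indeed, the commutator with a fixed
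element of $\tG_{Y'}$ defines a homomorphism $G_Y\to Z$.

\begin{lemma}\label{lem:proj}
Let $Y\subset S$ have genus $h\geq 9$. Let $U\neq 0$ be a complex representation of
$\tG_Y$ of dimension at most $2h+1$ on which $Z$ acts by scalars. Then $Z$ acts
trivially.
\end{lemma}

\begin{proof}
Choose $m=\lfloor h/3\rfloor$ disjoint subsurfaces $R_i\subset Y$ of genus three with
one boundary component. By homological stability~\cite{wa}, the map
$H_2(\Mod(R_i);\Z)\to H_2(G;\Z)$ is onto, so $\tG_{R_i}$ is perfect. An irreducible
submodule of $U$ for $\prod\tG_{R_i}$ is a tensor product. As $3^m>2h+1$, one tensor
factor has dimension at most two. By Theorem~\ref{thm:small}, the corresponding group
$\tG_{R_i}$ acts trivially on the endomorphisms of this factor. It therefore acts on
the factor by scalars, and hence trivially. This group contains $Z$.
\end{proof}

A \emph{handle} is a one-holed torus in $S$. A \emph{lantern} is a four-holed sphere in
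$S$ with connected complement. The group $G$ is transitive on isotopy classes of
handles and of lanterns. All essential and boundary curves of a lantern are
nonseparating in $S$. There are $g$ disjoint handles.

We fix a decomposition of $S$ into $k$ lanterns. Take copies $L_i$, $i\in\Z/k$, of an
oriented four-holed sphere. If $g\geq 12$, glue one boundary circle of $L_i$ to a
circle of $L_{i+1}$ and another to a circle of $L_{i+2}$, in the same way for all $i$.
If $g<12$, glue both to $L_{i+1}$. The result has genus $g$, and we identify it with
$S$. The shift $L_i\to L_{i+1}$ is an orientation-preserving diffeomorphism. For
$g\geq 12$, the union of any two of the $L_i$ has connected complement.

\section{Harmonic metrics on moduli spaces}

A Hermitian metric on a flat bundle is an equivariant map from the universal cover to
$\GL(n,\C)/{\rm U}(n)$, and so it has an energy. For a flat bundle on a compact Riemann
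surface $B$ with finitely many points removed, let $\E(B)$ be the infimum of these
energies. The following properties are of a standard kind.

\begin{lemma}\label{lem:energy}
\begin{enumerate}
\item A harmonic metric of finite energy has energy $\E(B)$.
\item If the monodromy is distal, then $\E(B)=0$.
\item Let a holomorphic family $B_\tau$ of punctured curves over a disc degenerate at
$\tau=0$ to a nodal curve, with the punctures distinct and away from the nodes. Let
$B^j$ be its components, punctured also at the nodes. Give the $B_\tau$, for real
$\tau>0$, flat bundles with constant monodromy, and give each $B^j$ the restricted
monodromy. Then $\limsup_{\tau\to0}\E(B_\tau)\leq\sum_j\E(B^j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify a neighborhood of a puncture with $[0,\infty)\times S^1$, with first
coordinate $s$. A map $u$ of finite energy has two properties there. By
Cauchy--Schwarz, the $L^2$ distance between $u(0,\cdot)$ and $u(s,\cdot)$ is
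$o(\sqrt s)$. Also, each interval $[T/2,T]$ contains an $s$ with
$\int_{\{s\}\times S^1}|du|^2=o(1/T)$.

(1) Join the harmonic map to any map of finite energy by the geodesic homotopy, and
truncate $B$ along such circles. The energy is convex along the homotopy. Its first
variation is a boundary term, which tends to zero by the two estimates.

(2) Take a flat filtration with unitary quotients $(U_i,h_i)$, numbered increasingly.
Split it smoothly, by a splitting that is parallel along the rays of each cylinder.
Extend $s$ to a smooth nonnegative function on $B$. For $R\geq1$, the metric
$\bigoplus(R+s)^{2i}h_i$ has energy density $O((R+s)^{-2})$, and hence energy $O(1/R)$.

(3) Choose metrics of finite energy on the $B^j$. The curve $B_\tau$ consists of compact
parts, whose conformal structures converge, together with cusps and long necks. On a
neck of length $3T$, use the given metrics from the two ends up to circles chosen as
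above. Interpolate geodesically on the remaining cylinder, whose length is between $T$
and $2T$. By convexity, the interpolation has energy $o(T)/T+T\cdot o(1/T)=o(1)$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $g\geq 3$. If $G$ is active on a module $V$, then $G_Y$ is active on $V$ for every
handle $Y$, or for every lantern $Y$.
\end{proposition}

\begin{proof}
We may assume that $V$ is complex and irreducible. Suppose that handles and lanterns
are both distal. We show that $G$ is bounded.

\step{Step 1: a nef class.}
By~\cite{lo1,bp}, there is a smooth projective Galois cover $\overline M$ of
$\overline{\mathcal M}_g$ whose boundary $D$ is a normal crossing divisor, and such
that $M=\overline M\setminus D$ is the quotient of Teichm\"uller space by a
torsion-free normal subgroup of finite index. The flat bundle on $M$ defined by $V$ is
semisimple, and its local monodromies are quasi-unipotent by Theorem~\ref{thm:qu}. Such
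a bundle has a tame pure imaginary pluriharmonic metric, unique up to flat
automorphisms, and its Higgs field $\theta$ is bounded with respect to the local
Poincar\'e metrics along $D$ \cite{jz,mo}. The form
\[
\omega=\sqrt{-1}\,\tr(\theta\wedge\theta^*)
\]
is closed, semipositive and invariant under the Galois group.

Locally $0\leq\omega\leq C\,dd^c\psi$, where $D=\{z_1\cdots z_l=0\}$ and
\[
\psi=|z|^2-\sum_{j\leq l}\log\log|z_j|^{-2}.
\]
By the Skoda--El Mir theorem, $\omega$ and $C\,dd^c\psi-\omega$ extend by zero to closed
positive currents. They have plurisubharmonic potentials with sum $C\psi$, so the
potential of $\omega$ is at least $C\psi$ minus a constant. Its Lelong numbers
therefore vanish, both on $\overline M$ and on every curve not contained in $D$. It
follows that $[\omega]$ is nef~\cite{de}. It also follows, by
Lemma~\ref{lem:energy}(1) and with a suitable normalization of the energy, that
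\begin{equation}\label{eq:energy}
\E(B)=\int_B\omega=[\omega]\cdot\overline B
\end{equation}
for every algebraic map from a punctured curve $B$ to $M$.

\step{Step 2: its degree on boundary curves.}
Let $Y$ be a handle or a lantern. Choose a multicurve $\sigma$ whose complement consists
of $Y$ and pairs of pants. It defines a one-dimensional stratum of
$\overline{\mathcal M}_g$. Let $F\subset\overline M$ be a complete irreducible curve
over this stratum. We claim that $[\omega]\cdot F=0$.

Choose an irreducible surface in $\overline M$ which contains $F$ and is not contained
in $D$. It has a hypersurface section $nF+C_0$, with $n>0$, such that no component of
$C_0$ lies in $D$. Put this section in a general pencil and apply semistable reduction.
We obtain a family $\overline B_\tau$ of curves mapping to $\overline M$, whose nodal
central fiber pushes forward to $nF+C_0$. Puncture the general fiber at the preimage of
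$D$. After adding more sections of punctures, each punctured component $B^j$ of the
central fiber maps into a single stratum.

If $B^j$ maps into $M$, then \eqref{eq:energy} applies to it. Otherwise it maps into $F$
or to a point of $D$. Its monodromy, read on $B_\tau$, then preserves the vanishing
multicurve, and induces on the complement of this multicurve the monodromy of the
normalized family of stable curves over $B^j$. So a finite index subgroup of the
monodromy lies in a conjugate of $G_Y\cdot\langle t_c:c\in\sigma\rangle$, or in a group
generated by commuting twists. Both groups are distal, and $\E(B^j)=0$ by
Lemma~\ref{lem:energy}(2). Now Lemma~\ref{lem:energy}(3) gives
\[
[\omega]\cdot(nF+C_0)=\lim_{\tau\to0}\E(B_\tau)\leq[\omega]\cdot C_0 .
\]
Since $[\omega]$ is nef, the claim follows.

\step{Step 3: the class vanishes.}
By Harer's theorem~\cite{ha}, $[\omega]$ is pulled back from a real class
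$a\lambda-\sum b_i\delta_i$, where $\lambda$ is the Hodge class and the $\delta_i$ are
the boundary classes. We use Faber's intersection numbers with the one-dimensional
strata \cite[Theorem 2.1]{gkm}. A nef class has $b_i\geq0$ for all $i$, and its degrees
on the strata of a handle and of a lantern are positive multiples of $a-12b_0+b_1$ and
of $b_0$. Thus $a=-b_1\leq0$. As $\lambda$ is nef, $[\omega]$ has nonpositive degree
with respect to an ample class. Hence $\omega=0$ and the metric is flat. So a finite
index subgroup of $G$ is bounded on $V$, and so is $G$.
\end{proof}

Let $\Lambda$ be the pure mapping class group of a sphere with five punctures. Let
$\Sp(m,1)$ be the isometry group of a quaternionic Hermitian form with one negative
direction. It contains ${\rm O}(m,1)$ and ${\rm U}(m,1)$. The rank computation in the
next proof goes back to Sampson and to Carlson and Toledo~\cite{ct}.

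\begin{proposition}\label{prop:five}
There is no homomorphism $\Lambda\to\Sp(m,1)$ such that, for every essential curve $c$,
the stabilizer of $c$ is active, and $t_c$ acts with finite order and fixes a negative
vector.
\end{proposition}

\begin{proof}
Suppose that there is one, and let $n\geq2$ be a multiple of the orders of the twists.
The surface $\overline{\mathcal M}_{0,5}$ is the quintic del Pezzo surface, and its
boundary consists of its ten lines. The cover $N$ with group
$H_1(\mathcal M_{0,5};\Z/n)$ is a smooth projective surface, branched to order $n$ along
these lines~\cite{hi}. The quotient of $\Lambda$ by the $n$-th powers of twists acts on
the universal cover $\widetilde N$, with point stabilizers generated by twists.

The image of $\Lambda$ fixes no boundary point of quaternionic hyperbolic space, since a
group that does so and is generated by torsion is distal. Its Zariski closure is
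therefore reductive. By Corlette's theorem~\cite{co}, there is a $\pi_1(N)$-equivariant
harmonic map $u$ from $\widetilde N$ to quaternionic hyperbolic space. Such maps form a
convex set on which the finite deck group acts, so we may take $u$ to be
$\Lambda$-equivariant.

The map $u$ is pluriharmonic and defines a Higgs bundle $(E\oplus E',\theta)$ on
$N$~\cite{si}. Here $E$ is the negative quaternionic line given by $u$, viewed as a
complex bundle of rank two. Both $E$ and $E'$ are holomorphic symplectic bundles. The
components of $\theta$ are a map $\beta:E\to E'\otimes\Omega^1$ and, up to sign, its
symplectic adjoint $\beta^t$.

The stabilizers of curves are unbounded, so $u$ is nonconstant over each of the ten
lines. Hence the class of $\sqrt{-1}\tr(\theta\wedge\theta^*)$ descends to a class with
positive degree on each line. The lines generate the cone of curves, so this class is
ample and has positive square. Consequently $v\mapsto\beta(v)$ is injective on the
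tangent planes over some open subset of $N$.

Let $v_1,v_2$ be a basis of such a plane, and let $p_i,q_i\in E'$ be the images under
$\beta(v_i)$ of a symplectic basis of $E$. The equation $\theta\wedge\theta=0$ gives
$p_1q_2=q_1p_2$ in ${\rm Sym}^2E'$. If $p_1$ and $q_1$ were independent, unique
factorization would make $\beta(v_2)$ a multiple of $\beta(v_1)$. Thus every $\beta(v)$
has rank at most one on this open set, and hence on all of $N$.

Let $C\subset N$ be a component over one of the lines. It is a Galois cover of $\PP^1$,
of some degree $\delta$, branched over three points, so $\deg K_C<\delta$. On $C$ the map
$\beta$ has generic rank one. Let $E_0\subset E$ be its kernel, and let $I\subset E'$ be
the line subbundle generated by its image. Then $\theta$ kills $E_0$ and $I$, and
$\beta^t$ maps $E'$ nontrivially into $E_0\otimes K_C$. A $\theta$-invariant subbundle of
a harmonic bundle has nonpositive degree, and has degree zero only if its orthogonal
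complement is also invariant~\cite{si}. So $\deg I\leq0$ and $\deg E_0<0$. Since
$\deg E=0$, the nonzero map $E/E_0\to I\otimes K_C$ gives
\[
0<-\deg E_0\leq\deg K_C<\delta .
\]

On the other hand, a twist fixing a point $x\in\widetilde N$ preserves the negative line
$u(x)$. It also fixes a negative vector, and no two negative vectors are orthogonal. So
it acts trivially on that line. Thus the isotropy groups of $C\to\PP^1$ act trivially on
the fibers of $E_0$, and $E_0$ descends to $\PP^1$. Then $\delta$ divides $\deg E_0$, a
contradiction.
\end{proof}

\section{Homomorphisms to groups of small real rank}

Theorem~\ref{thm:rank} follows from the next proposition. Its last assertion will be
used in the K\"ahler case.

\begin{proposition}\label{prop:simple}
Let $g\geq12$, and let $G$ act by automorphisms on a simple real Lie algebra $\fh$. If
$G$ is active on $\fh$, then $\fh$ has real rank at least $g$. If moreover
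$\fh=\mathfrak{sl}(n,K)$, then $n\geq2g$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:local}, there are subsurfaces $Y_1,\dots,Y_m$ with disjoint
interiors whose groups are active. They are either $m=g$ handles or the $m=k$ lanterns
$L_i$. By Lemma~\ref{lem:commute}(1), $\fh$ has real rank at least $11$, so it is
classical. Let $V$ be its standard module, over the appropriate $K$.

Suppose that the proposition fails. The list of classical real Lie algebras then shows
that one of the following holds:
\begin{enumerate}
\item[(I)] $\dim_KV\leq2k+1$;
\item[(II)] $V$ has an invariant nondegenerate Hermitian form with at most $k$ negative
directions.
\end{enumerate}
The outer automorphism group of $\fh$ is solvable and $G$ is perfect, so $G$ acts by
inner automorphisms. Hence $\tG$ acts on $V$, with $Z$ acting by central scalars. An
element has all its eigenvalues of modulus one on $V$ if and only if it does on $\fh$.
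In both cases, $w(V)\leq k+\frac12<g$.

\step{Step 1: complements act trivially.}
Let $p$ be the sum of $w(M)$ over the active composition factors $M$ of $V$ under
$\tG_{Y_i}$. It does not depend on $i$, and each term is at least one. Let $U$ be a
composition factor under $\prod\tG_{Y_i}$ on which $j(U)\geq1$ of the groups are active.
Lemmas~\ref{lem:commute}(2) and~\ref{lem:w} give $2^{j(U)-1}\leq w(U)<g$, and
\[
mp\leq\sum_Uj(U)\,w(U)\leq g(1+\log_2g).
\]
As $g\geq12$, this implies $2p\leq2g-7$.

Let $Y=Y_i$, and consider a composition factor under $\tG_Y\tG_{Y^c}$ on which $\tG_Y$ is
active. As a $\tG_Y$-module it is $M^\mu$, with $M$ irreducible and $\mu\leq p$. The group
$\tG_{Y^c}$ acts on it through $\GL(\mu,\End M)$. This gives a complex representation of
dimension at most $2\mu\leq2(g-3)-1$ in which $Z$ acts by the same scalars as on $V$. The
genus of $Y^c$ is at least $g-3\geq9$. By Lemma~\ref{lem:proj}, $Z$ acts trivially, so $V$
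is a $G$-module. By Theorem~\ref{thm:small}, $G_{Y^c}$ acts trivially on the factor.

Put $P=\prod G_{Y_i}$. We have shown that if $G_{Y_i}$ is active on a composition factor
of $V$ under $P$, then $P\cap G_{Y_i^c}$ acts trivially on it. Hence
$mp\leq w(V)\leq k+\frac12$. It follows that the $Y_i$ are the lanterns $L_i$ and that
$p=1$. So each $G_{L_i}$ is active on exactly one composition factor $M_i$, counted with
multiplicity. Fix a boundary curve $a$ of $L_1$. The twist $t_a$ lies in
$P\cap G_{L_i^c}$ for every $i$, so it acts trivially on every $M_i$.

\step{Step 2: case (I).}
The $M_i$ have the same dimension, which must be two. The sum of the generalized
eigenspaces of $t_a$ for eigenvalues other than $1$ therefore has $K$-dimension at most
one. The mapping class group of $S$ cut along $a$ preserves this sum, and acts trivially
on it by Theorem~\ref{thm:small}. Its image in $G$ contains $t_a$, so the sum is zero.
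Thus all nonseparating twists are unipotent.

On $M_1$ the boundary twists of $L_1$ are trivial, and the lantern relation reads
$t_xt_yt_z=1$. The twists $t_x$ and $t_y$ generate the image of $G_{L_1}$. By
Lemma~\ref{lem:unip}, $M_1$ is reducible, a contradiction.

\step{Step 3: case (II).}
Suppose that $U$ is an isotropic irreducible $P$-submodule. If some $G_{L_i}$ were active
on $U$, it would also be active on the dual factor $V/U^\perp$, which is impossible. So
all the $M_i$ occur in $U^\perp/U$. This space has index less than $k$, contrary to
Lemma~\ref{lem:w}.

Hence $V$ is an orthogonal sum of irreducible $P$-modules. Each $M_i$ is indefinite, so it
has exactly one negative direction, and the remaining summands are positive definite. In
particular $t_a$ lies in a compact group, and it has finite order by
Theorem~\ref{thm:qu}. So do all nonseparating twists.

By conjugation, every lantern $L$ has a unique active irreducible $G_L$-submodule
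$M_L\subset V$. It is nondegenerate and indefinite, and $G_{L^c}$ fixes it pointwise. It
is spanned by the vectors $\gamma v-v$ with $\gamma\in G_L$ and $v\in M_L$. Therefore
$M_L\perp M_{L'}$ whenever $L$ and $L'$ have disjoint interiors.

Cut $L_2$ into two pairs of pants, one adjacent to $L_1$ and the other to $L_3$. Attach
them to $L_1$ and $L_3$ respectively. We obtain five-holed spheres $F_1$ and $F_2$, each
with connected complement. Let $V_j$ be the span of the $M_L$ with $L\subset F_j$. The
spaces $V_1,V_2,M_4,\dots,M_k$ are pairwise orthogonal. So $V_1$ and $V_2$ together have
at most three negative directions, and one of them, say $V_1$, has exactly one.

The boundary twists of $F_1$ act trivially on $V_1$. Hence $\Lambda$ acts on the quotient
of $V_1$ by its radical, which gives a homomorphism to some $\Sp(m',1)$. Every essential
curve $c$ in $F_1$ is a boundary component of a lantern $L\subset F_1$, and $M_L$ embeds
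in this quotient. The twist $t_c$ has finite order and fixes $M_L$ pointwise, and the
stabilizer of $c$ is active on $M_L$. This contradicts Proposition~\ref{prop:five}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:rank}}
Fix a faithful representation of $H$. It suffices to prove that $G$ is distal. If
$r\leq g-2$, this follows from Proposition~\ref{prop:local} and
Lemma~\ref{lem:commute}(1).

Let $g\geq12$ and $r\leq g-1$. Passing to the sum of the composition factors, we may
assume that the Zariski closure of the image is reductive. Its Lie algebra has at most
$g-1$ noncompact simple ideals. So $G$ preserves each of them, and it is distal on each
by Proposition~\ref{prop:simple}. If $\exp h$ is the hyperbolic part of an element of the
image, then $h$ lies in the split part of the center of the Lie algebra. This part has
dimension at most $g-1$, so $G$ centralizes it by Theorem~\ref{thm:small}. Being perfect,
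$G$ has determinant one on each eigenspace of $h$. Hence $h=0$. \qed

\section{Homomorphisms to $\Aut(X)$}

Let $G$ act on a compact connected K\"ahler manifold $X$ of dimension $d$. Put
$W=H^{1,1}(X;\R)$, and let $\Phi$ be the intersection form, a symmetric $d$-linear form on
$W$. We first attach $d$ exponents to each finitely generated abelian subgroup $A$ of $G$,
using the construction of~\cite{ds,zh}.

For a symmetric form $\Psi$ of degree $e\geq1$ on $W$, write $\Psi_v=\Psi(v,\cdot)$ and
$W_\Psi=W/\{v:\Psi_v=0\}$. By the hard Lefschetz theorem, $W_\Phi=W$. Call a vector of
$W_\Psi$ \emph{nef} if it is a nonzero limit of images of K\"ahler classes. Suppose that
$A$ preserves $\Psi$ up to positive scalars, and let $v$ be a nef eigenvector of $A$, say
$fv=e^{\mu(f)}v$. We call the passage from $\Psi$ to $\Psi_v$ a \emph{contraction} with
\emph{exponent} $\mu\in\Hom(A,\R)$.

We only consider forms $\Psi$ obtained from $\Phi$ by successive contractions. They are
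nonzero limits of forms $\Phi(\kappa_1,\dots,\kappa_{d-e},\cdot)$ with K\"ahler
$\kappa_i$, and so they are positive on K\"ahler classes. By the mixed Hodge index
theorem~\cite{dn}, the form $\Psi(\cdot,\cdot,\kappa_3,\dots,\kappa_e)$ has exactly one
positive direction. We record two consequences.

\begin{enumerate}
\item[(a)] Let $M\subset W_\Psi$ be a nonzero $A$-invariant subspace spanned by nef
vectors, and let $f\in A$. Then $M$ contains a nef eigenvector of $A$ on which $f$ acts by
its spectral radius on $M$.
\item[(b)] If $v,w\in W_\Psi$ are nef and $\Psi(v,w,\cdot)=0$, then $v$ and $w$ are
proportional.
\end{enumerate}

The nef cone contains no line, so (a) follows from the Perron--Frobenius theorem for
cones, applied first to $f$ and then to generators of $A$. For (b), note that orthogonal
vectors in the closed positive cone of a Lorentzian form are proportional. So the ratio
$\Psi(v,\kappa_2,\dots,\kappa_e)/\Psi(w,\kappa_2,\dots,\kappa_e)$ does not depend on
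$\kappa_2$. By symmetry it is constant.

\begin{lemma}\label{lem:jh}
Let $\Sigma\subset\Hom(A,\R)$. Any two maximal sequences of contractions of $\Psi$ with
exponents in $\Sigma$ have the same exponents up to order, and end at proportional forms.
\end{lemma}

\begin{proof}
We use induction on the degree. Let the sequences begin with $v$ and $w$. If these are
proportional, apply the induction hypothesis to $\Psi_v$. Otherwise, by (b), the form
$\Psi(v,w,\cdot)$ is a contraction of both $\Psi_v$ and $\Psi_w$. Continue from it to a
maximal sequence, and apply the induction hypothesis to $\Psi_v$ and to $\Psi_w$.
\end{proof}

Taking $\Psi=\Phi$ and no restriction on the exponents, we get a well-defined multiset
$\mu_1,\dots,\mu_d$, the \emph{exponents of $A$}. The exponents of a subgroup of $A$ are
their restrictions.

\begin{lemma}\label{lem:sum}
Let $A'\subset A$ be a subgroup commuting with $G_Y$, and let $f\in A\cap G_Y$. For every
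$\nu\in\Hom(A',\R)$, the sum of the $\mu_j(f)$ over those $j$ with $\mu_j|_{A'}=\nu$ is
zero.
\end{lemma}

\begin{proof}
Choose $a\in A'$ on which distinct restrictions $\mu_j|_{A'}$ take distinct values. By
(a), we can contract at each step with an eigenvector of $A$ that realizes the spectral
radius of $a$. The spaces $W_\Psi$ are successive quotients, so
$\mu_1(a)\geq\dots\geq\mu_d(a)$. For $c\in\R$, the initial segment with $\mu_j(a)>c$ is a
maximal sequence for $\langle a\rangle$ with exponents greater than $c$. By
Lemma~\ref{lem:jh}, $G_Y$ preserves its final form up to a positive character. This
character is trivial by Theorem~\ref{thm:qu}, since $G_Y$ is generated by twists.
Evaluating it on $f$ gives $\sum_{\mu_j(a)>c}\mu_j(f)=0$. Now vary $c$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:kahler}(1)}
Multiplying $X$ by a projective space with trivial action, we may assume that $d=2k+1$. By
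the theorems of Gromov and Yomdin, the entropy of an automorphism is the logarithm of its
spectral radius on cohomology. It vanishes if the spectral radius on $W$ is one;
see~\cite{di}. So suppose, for a contradiction, that $G$ is active on $W$.

\step{Step 1: the exponents.}
By Proposition~\ref{prop:local}, there are conjugate elements $f_i\in G_{Y_i}$,
$1\leq i\leq m$, with spectral radius $e^\lambda>1$ on $W$. Here the $Y_i$ are $g$ disjoint
handles, or they are the lanterns $L_i$ and the $f_i$ are permuted by the shift. Let $A$ be
generated by the $f_i$, and regard its exponents as points of $\R^m$.

By Lemma~\ref{lem:sum}, if an exponent has nonzero $i$-th coordinate, then there is another
one whose $i$-th coordinate has the opposite sign and whose other coordinates are the same.
So a set $I$ which is the support of an exponent is the support of at least $2^{|I|}$
exponents. By (a), the supports cover $\{1,\dots,m\}$. As there are only $2k+1$ exponents,
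we must have $m=k$, and the nonempty supports are disjoint and have at most two elements.

Suppose that $\{1,j\}$ is a support with two elements. By the shift, so is $\{2-j,1\}$, and
hence $j=1+k/2$. By the change of coordinates principle, the pair $(f_1,f_{1+k/2})$ is
conjugate in $G$ to $(f_1,f_4)$. So some exponent is nonzero on both $f_1$ and $f_4$, which
is impossible since $k\geq11$. Thus the nonempty supports are singletons. The $f_i$ have the
same number of nonzero exponents, and this number must be two. Therefore the exponents are
$0$ and $\pm\lambda e_i$, each occurring once, where $e_1,\dots,e_k$ is the standard basis.

By (b), two nef eigenvectors of $A$ in $W$ which are not proportional can begin a sequence
of contractions. So they have different exponents, and $A$ has at most $2g-1$ nef
eigenlines. By (a), there are nef eigenvectors $x_i^\pm$ with exponents $\pm\lambda e_i$. We
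also list them as $x_1,\dots,x_{2k}$. Fix a K\"ahler class $\kappa$. Then
\begin{equation}\label{eq:x}
\Phi(x_l,x_l,\cdot)=0\quad\text{and}\quad\Phi(x_1,\dots,x_{2k},\kappa)>0 .
\end{equation}
The equality holds because no exponent is repeated. The inequality holds because, by (b),
contracting with a nef eigenvector cannot kill one with a different exponent.

Let $f=f_i^{\pm1}$, $x=x_i^\pm$ and $y=f^n\kappa$. The Lorentzian form
$q=\Phi(\cdot,\cdot,\kappa,\dots,\kappa)$ satisfies
\[
q(y,y)\,q(x,\kappa)\leq2\,q(x,y)\,q(y,\kappa).
\]
By (a), $f$ has spectral radius at most one on $W_{\Phi_x}$, so $q(x,y)$ grows
subexponentially in $n$. The first two dynamical degrees, which are the growth rates of
$q(y,\kappa)$ and $q(y,y)$, therefore satisfy $d_2\leq d_1=e^\lambda$. Truong~\cite{tr}
proved that if $d_1^2>d_2$, then $d_1$ is a simple eigenvalue on $W$ and is the only one of
modulus greater than $\sqrt{d_2}$. Hence
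\begin{equation}\label{eq:gap}
\begin{gathered}
\text{$e^\lambda$ is a simple eigenvalue of $f_i^{\pm1}$ on $W$,}\\
\text{and its other eigenvalues have modulus at most $e^{\lambda/2}$.}
\end{gathered}
\end{equation}

\step{Step 2: an invariant subquotient.}
Let $H$ be the identity component of the group of real points of the Zariski closure of $G$
in $\GL(W)$. Replacing the $f_i$ by a common power, we may assume that $A$ acts through $H$.
There are at most $2g-1$ nef lines invariant under $H$. So $G$ preserves each of them and,
being perfect, fixes it pointwise. Hence the span $M_l$ of $Hx_l$ has dimension at least two.
It is spanned by nef classes.

Conversely, let $M$ be an $H$-invariant subspace of dimension at least two which is spanned
by nef classes. We claim that it contains some $x_l$. If not, then $A$ is distal on $M$ by
(a), and $M$ contains a nef eigenvector $z$ with exponent $0$. By (b), the image of $M$ in
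$W_{\Phi_z}$ is nonzero. By (a), it contains another nef eigenvector with exponent $0$. This
contradicts Step~1.

The minimal such subspaces are therefore among the $M_l$. There are at most $2k$ of them, so
$G$ preserves each one. After renumbering, and inverting all $f_i$ if necessary, we may assume
that the span $M$ of $Hx_1^+$ is $G$-invariant and that $x_1=x_1^+$.

By \eqref{eq:gap}, $e^\lambda$ is not an eigenvalue of $f_1$ on any proper $H$-submodule of
$M$. So $M$ has a unique maximal proper $H$-submodule $M'$, and $G$ acts on $M/M'$. Choose a
reductive Levi subalgebra $\fl$ of the Lie algebra of $H$, and a maximal split subalgebra
$\fa\subset\fl$ containing the logarithms $h_i$ of the hyperbolic parts of the $f_i$. Let $U$
be an $\fl$-invariant complement to $M'$ in $M$. It is irreducible, and by \eqref{eq:gap} it
contains all the $x_i^+$, since the $f_i$ are conjugate in $G$.

The center of $\fl$ preserves the line $\R x_1$, so it acts on $U$ by scalars. These vanish
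because $G$ has determinant one on $M/M'$. Let $\fg$ be the sum of the simple ideals of $\fl$
which act nontrivially on $U$. It is identified with the Lie algebra of the image of $H$ in
$\GL(M/M')$, so $G$ acts on it. Put $\fa_0=\fa\cap\fg$. By \eqref{eq:gap}, each $x_i^\pm$ is
an eigenvector of $\fa_0$; call its weight $\chi_i^\pm$. Again by \eqref{eq:gap}, the weight
$\chi=\chi_1^+$ is the highest restricted weight of $U$ for an order that makes $h_1$
dominant, and its weight space is a line. As $x_1$ generates $U$, every simple ideal of $\fg$
moves this line. So every simple ideal is noncompact, and both $\chi$ and $h_1$ have nonzero
components on it.

\step{Step 3: the weights $\chi_i^\pm$ span the dual of $\fa_0$.}
Suppose that $0\neq b\in\fa_0$ kills all the $x_l$. Consider the forms
\[
q_l(v,w)=\Phi(v,w,x_1,\dots,\widehat{x_l},\dots,x_{2k}).
\]
Each has at most one positive direction. By \eqref{eq:x}, the vector $x_l$ is isotropic for
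$q_l$ and is not in its kernel, so $W/\ker q_l$ is Lorentzian. The element $b$ acts on this
space as a real diagonalizable infinitesimal isometry which kills an isotropic vector. It
therefore acts as zero. Thus every eigenvector of $b$ with nonzero eigenvalue lies in the
kernel of every $q_l$.

In an irreducible root system, the roots which are not orthogonal to a given nonzero vector
span the whole space. So there is a restricted root $\beta$ with $\beta(b)\neq0$ and
$\langle\beta,\chi\rangle<0$. Choose $E\in\fg_\beta$ and $E'\in\fg_{-\beta}$ belonging to an
$\mathfrak{sl}_2$-triple. Then $E'x_1=0$ and $E'Ex_1=cx_1$ with $c\neq0$. The vectors
$u=Ex_1$, $E^2x_1$ and $w_l=E'x_l$ lie in the kernels of all the forms $q_j$.

For $2\leq l\leq2k$, put
\[
r_l(v,w)=\Phi(v,w,\kappa,x_2,\dots,\widehat{x_l},\dots,x_{2k}).
\]
The invariance of $\Phi$ under $E'$, applied to $(u,x_2,\dots,x_{2k},\kappa)$, gives
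\begin{equation}\label{eq:inv}
c\,\Phi(x_1,\dots,x_{2k},\kappa)+\sum_{l=2}^{2k}r_l(u,w_l)+q_1(u,E'\kappa)=0 .
\end{equation}
The last term is zero. Differentiating the identity $\Phi(\gamma x_l,\gamma x_l,\cdot)=0$,
which holds for $\gamma\in H$, we find
\[
\Phi(x_1,u,\cdot)=\Phi(x_l,w_l,\cdot)=0,\qquad
\Phi(u,u,\cdot)=-\Phi(x_1,E^2x_1,\cdot).
\]
Moreover $r_l(u,x_l)=q_1(u,\kappa)=0$ and $r_l(w_l,x_1)=q_l(w_l,\kappa)=0$. So $u$ and $w_l$
are $r_l$-orthogonal to the hyperbolic plane spanned by $x_1$ and $x_l$. By the Hodge index
theorem, $r_l$ is negative semidefinite on the orthogonal complement of this plane. Since
$r_l(u,u)=-q_l(E^2x_1,\kappa)=0$, the Cauchy--Schwarz inequality gives $r_l(u,w_l)=0$. Now
\eqref{eq:inv} contradicts \eqref{eq:x}.

\step{Step 4: conclusion.}
By Step~3, $\fg$ has real rank $r\leq2k$. It has at most $2k$ simple ideals, so $G$ preserves
each of them, and $G$ is active on each by Step~2. By Proposition~\ref{prop:simple}, $\fg$ is
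simple, $r\geq k+1\geq12$, and $\fg$ is not $\mathfrak{sl}(r+1,K)$. Its restricted root system
is therefore of type $B_r$, $C_r$, $BC_r$ or $D_r$.

We claim that $-\chi$ is a weight of $U$. In the first three types the Weyl group contains
$-1$. In type $D_r$, it suffices to show that $\chi$ is orthogonal to the two simple roots
attached to the half-spin representations. Suppose that $\alpha$ is one of them and that
$\langle\chi,\alpha\rangle>0$. Then $\chi-\alpha$ is a weight, so $\alpha(h_1)\geq\lambda/2$ by
\eqref{eq:gap}. In the expression of $\chi$ as a nonnegative combination of simple roots,
$\alpha$ has coefficient at least $r/4\geq3$. Hence $\lambda=\chi(h_1)\geq3\lambda/2$, which is
absurd. This proves the claim.

In the same way, each $-\chi_i^+$ is a weight of $U$. Its value on $h_i$ is $-\lambda$, so by
\eqref{eq:gap} its weight vector is $x_i^-$. Thus $\chi_i^-=-\chi_i^+$, and Step~3 gives
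$r\leq k$. This contradiction proves (1). \qed

\subsubsection{Proof of Theorem~\ref{thm:kahler}(2)}
Let $d=\dim X\leq2g-1$, and let $\Gamma$ be the image of $\phi$. By (1) and Kronecker's
theorem, all eigenvalues of $\Gamma$ on $H^2(X;\C)$ are roots of unity. So a congruence subgroup
of $\Gamma$ acts unipotently. By the theorem of Fujiki and Lieberman~\cite{fu,li}, the identity
component $\Aut^0(X)$ has finite index in the kernel of the action on $H^2(X;\R)$. Hence
$\Gamma/(\Gamma\cap\Aut^0(X))$ is virtually nilpotent.

Let $\fs$ be the quotient of the Lie algebra of $\Aut^0(X)$ by its radical. If $G$ acts
trivially on $\fs$, then $\Gamma\cap\Aut^0(X)$ is solvable, and $\Gamma$ is virtually solvable.
Suppose that $G$ acts nontrivially on $\fs$.

We use the standard bounds for holomorphic actions of complex semisimple groups; see~\cite{cz}.
The rank of $\fs$ is at most $d$. Each simple ideal has a proper subalgebra of codimension at
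most $d$, the stabilizer of a general point. It is therefore exceptional, or
$\mathfrak{sl}_n$ or $\mathfrak{sp}_n$ with $n\leq d+1$, or $\mathfrak{so}_n$ with $n\leq d+2$.
Here $n$ is the dimension of the standard module. In particular $G$ preserves each simple
ideal, and acts on it by inner automorphisms. Let $\fs_0$ be one on which it acts nontrivially.

Since $G$ is perfect, Theorem~\ref{thm:kw} shows that every nontrivial representation of
dimension less than $2g^2-g-1$ has $H_1(S;\C)$ as a composition factor. The Zariski closure of
its image then has rank at least $g$. An exceptional algebra has dimension at most
$248<2g^2-g-1$ and rank at most $8$, so $\fs_0$ is classical.

By Lemma~\ref{lem:proj}, $G$ acts linearly on the standard module of $\fs_0$, and $H_1(S;\C)$
occurs in it exactly once. If $\fs_0$ were orthogonal, this self-dual factor would inherit an
invariant nondegenerate symmetric form, and it has none. So $\fs_0$ is $\mathfrak{sl}_{2g}$ or
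$\mathfrak{sp}_{2g}$, and $d=2g-1$. In these algebras, a proper subalgebra of codimension at
most $2g-1$ is the stabilizer of a line or of a hyperplane. Hence a general orbit in $X$ is
open and isomorphic to $\PP^{2g-1}$. It is also closed, so it equals $X$. Finally, $\phi$ is a
nontrivial projective representation of dimension $2g$. By Lemma~\ref{lem:proj} and
Theorem~\ref{thm:kw}, it is the action on $\PP(H_1(S;\C))$. \qed

\subsubsection{Proof of Corollary~\ref{cor:ivanov}}
If all finite index subgroups of $G$ have finite abelianization, then every virtually solvable
quotient of $G$ is finite, and Theorem~\ref{thm:kahler} applies.

Conversely, let $G_0$ be a finite index subgroup with infinite abelianization. We may assume
that it is normal. Let $Q=G/G_0$ act freely on a compact Riemann surface $C$, and let
$\mathcal L$ be the pullback of a line bundle of large degree on $C/Q$. Then
$H^0(C,\mathcal L)$ contains the regular representation of $Q$. By Shapiro's lemma, there is a
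cocycle $G\to H^0(C,\mathcal L)$ whose restriction to $G_0$ is a nonzero homomorphism. It
defines an action of $G$ on the total space of $\mathcal L$ by fiberwise affine maps, with
infinite image. This action extends to the ruled surface $\PP(\mathcal L\oplus\mathcal O_C)$.
\qed

\end{document}
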